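\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
\newtheorem{ther}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lem}[ther]{Lemma}
\newtheorem{prop}[ther]{Proposition}
\newtheorem{cor}[ther]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[ther]{Definition}
\newtheorem{exam}[ther]{Example}

\begin{document}
\title[A form of the Eisenbud--Goto conjecture for all varieties]{On a form of the Eisenbud--Goto conjecture that holds for all varieties}
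\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The regularity of a projective variety is not bounded by any polynomial in its degree. We prove that it is bounded by the degree itself if the free resolution is replaced by a complex that is exact off the variety and maps onto its coordinate ring. This holds in every dimension and characteristic, with no condition on the singularities. We deduce Caviglia's inequality for tensor products of finite length with degree in place of regularity, a sharp Nullstellensatz that is additive in the degrees of the varieties, Macaulay's theorem on an arbitrary variety, and an additive bound for the regularity of points and curves obtained by intersecting varieties.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $\KK$ be an algebraically closed field and $S=\KK[x_0,\dots,x_n]$. The regularity $\reg(X)$ of a subscheme $X\subset\PP^n$ is the least $r$ such that the $i$-th syzygies of its saturated ideal $I_X$ are generated in degrees at most $r+i$ for every $i$. Eisenbud and Goto \cite{EG} conjectured that a nondegenerate variety satisfies
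\[
\reg(X)\leq\deg(X)-\codim(X)+1 .
\]
Gruson, Lazarsfeld and Peskine \cite{GLP} proved this for irreducible curves. Giaimo \cite{Gia} extended it to connected reduced curves, using Caviglia's inequality \cite{Cav}
\begin{equation}\label{E:Caviglia}
\reg(M\otimes N)\leq\reg(M)+\reg(N)\qquad\text{if }\dim\Tor_1(M,N)\leq 1 .
\end{equation}
In higher dimension even the weak form $\reg(X)\leq\deg(X)$ is false. McCullough and Peeva \cite{MP} showed that no polynomial in the degree bounds the regularity, and Han and Kwak \cite{HK} found surfaces whose regularity exceeds their degree.

The weak form asks for a resolution of $S/I_X$ whose $i$-th term is generated in degrees at most $\deg(X)-1+i$. Many arguments, however, need only a complex that is exact off $X$. We show that such a complex always exists. The statement uses the arithmetic degree, recalled in Section 1. For a reduced scheme this is the sum of the degrees of the components.

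\begin{main}
Let $I\subset S$ be a proper homogeneous ideal of arithmetic degree $d$. There is a bounded complex
\[
G:\quad\cdots\to G_2\to G_1\to G_0
\]
of finitely generated graded free $S$-modules such that
\begin{enumerate}
\item[(i)] $G_i$ is generated in degrees at most $d-1+i$;
\item[(ii)] the homology of $G$ is supported on $V(I)$;
\item[(iii)] there is a surjection $H_0(G)\to S/I$ of degree zero.
\end{enumerate}
\end{main}

The extra homology does no harm when $X$ is intersected with something that it meets in small dimension. Several consequences of the false conjecture are therefore true, and we prove them in Section 3. First, if $N/IN$ has finite length, then
\[
\reg(N/IN)\leq\reg(N)+d-1,
\]
however large the regularity of $I$ may be. Second, if varieties $X_1,\dots,X_k$ of degrees $d_1,\dots,d_k$ have no common point, then
\[
I_{X_1}+\dots+I_{X_k}\ \text{ contains every form of degree }\ \textstyle\sum_i(d_i-1)+1 .
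\]
Third, the same number bounds the regularity of $X_1\cap\dots\cap X_k$ if this scheme is finite, or if it is a curve along which each $X_i$ is generically smooth. Fourth, forms of degrees $b_0,\dots,b_s$ without common zeros on a variety of dimension $s$ and degree $d$ generate its coordinate ring in all degrees $\geq\sum_i(b_i-1)+d$. Section 4 shows that these bounds are sharp and that the smoothness hypothesis in our general inequality is needed.

For hypersurfaces the second statement is Macaulay's theorem, and isolated components of intersections of hypersurfaces were studied by Chardin and Philippon \cite{CP}. For arbitrary varieties, Koll\'ar's B\'ezout theorem \cite[Theorem 1.1]{Kol} gives the exponent $(n+1)\prod d_i$. Cutting out each $X_i$ by cones and applying Macaulay's theorem gives $(n+1)(\max d_i-1)+1$. A dimensional factor of the same kind separates Mumford's regularity bound for smooth varieties \cite{BM} from the conjecture, and the Main Theorem removes it for these problems. The fourth statement was known with $\reg(X)$ in place of $d$; see \cite{AW}. For linear forms in characteristic zero it is Vasconcelos' bound on reduction numbers \cite{Vas}.

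The proof starts from a finite linear projection of $X$ onto a projective space. Over a splitting cover of that space, $X$ becomes a union of $d$ linear subspaces. For linear subspaces over a field, the bound $\reg\leq d$ is due to Derksen and Sidman \cite{DS}, and for the product of their ideals to Conca and Herzog \cite{CH}. We use the tensor product of the truncated Koszul complexes of the $d$ subspaces. The product of their ideals refines the Chow equations used in \cite{Kol}. The difficulty is that the cover has no useful regularity bound. We avoid it by tensoring with a module on the cover that has regularity zero and still maps onto the base ring. In positive characteristic this module comes from Frobenius, in the spirit of Ma's lim Ulrich sequences \cite{Ma}. Reading off regularity from a complex with small homology is a technique of \cite{GLP}, and our version of it follows \cite{EHU}.

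Two limitations should be stated. Our bounds do not contain the codimension term, so for a reduced curve we recover only $\reg\leq\deg$ and not Giaimo's theorem. Also, the Main Theorem does not settle the original conjecture for smooth varieties.

\section{Notation}

We use the following conventions.
\begin{itemize}
\item $\KK$ is algebraically closed of any characteristic, $S=\KK[x_0,\dots,x_n]$, and $\m=(x_0,\dots,x_n)$. Ideals and modules are graded and finitely generated, apart from local cohomology modules and the primes at which we localize. Maps have degree zero unless stated otherwise. The dimension of a module is its Krull dimension.
\item $a_j(N)$ is the largest degree in which $H^j_\m(N)$ is nonzero, or $-\infty$. Thus $\reg(N)=\max_j(a_j(N)+j)$.
\item A \emph{free complex} is a bounded complex $F$ of finitely generated graded free $S$-modules with $F_i=0$ for $i<0$. We write $t_i(F)$ for the largest degree of a basis element of $F_i$, or $-\infty$ if $F_i=0$. We call $F$ \emph{$r$-regular} if $t_i(F)\leq r+i$ for all $i$.
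\item $\HH^j_\m$ is local hypercohomology, with $F_i$ placed in cohomological degree $-i$.
\item For an associated prime $P$ of $S/I$, let $\mu_P$ be the length of $H^0_P((S/I)_P)$. The \emph{arithmetic degree} of $I$ is $\sum_P\mu_P\deg(S/P)$, where $\deg(S/\m)=1$; see \cite{BM}. For a reduced subscheme $X$ we write $\deg(X)$ for the arithmetic degree of $I_X$.
\end{itemize}

\section{Proof of the Main Theorem}

We obtain $G$ as the cone of a map of complexes. The following definition is arranged to behave well under products of ideals, which reduces the problem to primes.

\begin{defn}
Let $d\geq 1$. A \emph{$d$-approximation} of an ideal $I$ consists of a $d$-regular free complex $E$, a $0$-regular free complex $F$, a morphism $\varphi:E\to F$, and a surjection $\lambda:H_0(F)\to S$, such that
\begin{enumerate}
\item[(a)] $\varphi$ is a quasi-isomorphism at every prime not containing $I$;
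\item[(b)] $\lambda(\varphi(H_0(E)))\subset I$.
\end{enumerate}
It is \emph{tight} at a prime $\q$ if $I$ annihilates $(\coker H_0(\varphi))_\q$.
\end{defn}

The first lemma supplies the module that will take the place of the splitting cover.

\begin{lem}\label{L:module}
Let $A=\KK[\theta_0,\dots,\theta_s]$ be a standard graded polynomial ring, and let $T\supset A$ be a standard graded domain that is finite over $A$. There is a finitely generated graded $T$-module $M$, of regularity at most $0$ over $A$, with an $A$-linear surjection $\lambda:M\to A$.
\end{lem}

\begin{proof}
\textbf{Case a:} $\KK$ has characteristic zero.

Let $\pi:Y=\Proj(T)\to\PP^s$ be the given finite map, and let $\nu:Y'\to Y$ be a projective resolution of singularities. Put $\mathcal M=(\nu_*\omega_{Y'})(s+1)$. The Grauert--Riemenschneider theorem says that $R^i\nu_*\omega_{Y'}=0$ for $i>0$. The Kawamata--Viehweg theorem says that $H^i(\omega_{Y'}\otimes L)=0$ for $i>0$ when $L$ is nef and big. (For both, see \cite[Section 4.3]{Laz}.) Hence for $1\leq i\leq s$,
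\[
H^i(Y,\mathcal M(-i))=H^i\bigl(Y',\omega_{Y'}\otimes\nu^*\OO_Y(s+1-i)\bigr)=0 .
\]
So $\pi_*\mathcal M$ is a $0$-regular sheaf, and $M=\bigoplus_{t\geq0}H^0(Y,\mathcal M(t))$ has regularity at most $0$ over $A$. The trace $\pi_*\nu_*\omega_{Y'}\to\omega_{\PP^s}$ is split by pullback of forms divided by $\deg(\pi)$. Twisting by $s+1$ gives a split surjection $\pi_*\mathcal M\to\OO_{\PP^s}$, which induces $\lambda$.

\textbf{Case b:} $\KK$ has characteristic $p>0$.

Since $T$ has positive rank over $A$, there is a nonzero $A$-linear map $\psi:T\to A$, homogeneous of some degree $c$. Choose a homogeneous $u\in T$ with $f=\psi(u)\neq0$. Let $q$ be a power of $p$ with
\[
q>\deg(f)\qquad\text{and}\qquad q-s-1-c>\max_j a_j(T).
\]
Put $b=(q-1)(s+1)-c$. Let $M_t=T_{qt+b}$ for $t\in\mathbb Z$, and let $g\in T$ act on $M=\bigoplus_tM_t$ as multiplication by $g^q$. This is a graded $T$-module. It is finite over $A$, because it is a summand of $T$ as a module over $A^q=\KK[\theta_0^q,\dots,\theta_s^q]$.

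The \v Cech complex on $\theta_0^q,\dots,\theta_s^q$ shows that
\[
H^j_{A_+}(M)_t=H^j_{A_+}(T)_{qt+b}.
\]
If $j\leq s+1$ and $t>-j$, then $t\geq-s$, so $qt+b\geq q-s-1-c$ and the right side vanishes. Thus $\reg(M)\leq0$.

Every $g\in A$ is uniquely of the form $\sum_\alpha g_\alpha^q\,\theta^\alpha$ with $0\leq\alpha_i<q$. Let $\beta=(q-1,\dots,q-1)$ and $\tau(g)=g_\beta$. Then $\tau$ is additive, $\tau(h^qg)=h\tau(g)$ for $h\in A$, and $\tau$ maps $A_{qt+(q-1)(s+1)}$ to $A_t$. Hence $\lambda=\tau\psi:M\to A$ is $A$-linear of degree zero. Choose a monomial $\theta^\alpha$ occurring in $f$. Then $\theta^{\beta-\alpha}u$ lies in $M_0$, and its image under $\lambda$ is the $q$-th root of the coefficient of $\theta^\alpha$ in $f$. This is a nonzero constant, so $\lambda$ is surjective.
\end{proof}

Now let $P\neq\m$ be a homogeneous prime, and let $R=S/P$ have dimension $s+1$ and degree $d$. Choose linear forms $\theta_0,\dots,\theta_s$ such that $R$ is finite over $A=\KK[\theta_0,\dots,\theta_s]$, and write $S=A[y_1,\dots,y_e]$. The next lemma splits $V(P)$ into $d$ linear pieces.

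\begin{lem}\label{L:sheets}
There are a standard graded domain $T\supset A$, finite over $A$, and elements $\xi_{a,i}\in T_1$ for $1\leq a\leq d$ and $1\leq i\leq e$, such that the ideals
\[
J_a=(y_1-\xi_{a,1},\dots,y_e-\xi_{a,e})\ \subset\ T'=T[y_1,\dots,y_e]
\]
have the following properties.
\begin{enumerate}
\item[(1)] $PT'\subset J_a$ for every $a$.
\item[(2)] $h\,J_1\cdots J_d\subset PT'$ for some nonzero $h\in A$.
\item[(3)] If $\Spec(R)\to\Spec(A)$ is \'etale at a closed point $z$, then $PT'\subset J_1\cdots J_d$ locally at every point of $\Spec(T')$ over $z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q$ be the fraction field of $A$. The field $R\otimes_AQ$ has degree $d$ over $Q$; let $Q'$ be its normal closure. The algebra $Q'[y]/PQ'[y]$ has dimension $d$ over $Q'$, and all its residue fields equal $Q'$. It therefore has a composition series with factors
\[
Q'[y]/\bigl(y_1-\sigma_a(y_1),\dots,y_e-\sigma_a(y_e)\bigr),\qquad 1\leq a\leq d,
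\]
where $\sigma_1,\dots,\sigma_d$ run through the $A$-embeddings of $R$ in $Q'$, with repetitions in the inseparable case. Put $\xi_{a,i}=\sigma_a(y_i)$, and let $T$ be the $A$-algebra that these elements generate.

The ring $T$ is a quotient of the finite graded $A$-algebra $R\otimes_A\dots\otimes_AR$ by a prime lying over $(0)\subset A$. By incomparability this prime is minimal, so it is homogeneous. Thus $T$ is standard graded and the $\xi_{a,i}$ have degree one. Also $T\otimes_AQ=Q'$.

Statement (1) holds because the map $S\to T'/J_a=T$ factors through $\sigma_a$. The product of the annihilators of the composition factors annihilates $Q'[y]/PQ'[y]$. Clearing denominators gives (2).

In the situation of (3) the field extension is separable, so the $\sigma_a$ are distinct. The $V(J_a)$ are then distinct sections of $\Spec(T'/PT')\to\Spec(T)$, and this morphism is \'etale at each point $z'$ over $z$. A section through $z'$ contains an open neighborhood of $z'$, so its ideal agrees with $PT'$ at $z'$. Two sections through $z'$ agree on a nonempty open subset of the integral scheme $\Spec(T)$, so they are equal. Hence at $z'$ the product $J_1\cdots J_d$ is either $PT'$ or the unit ideal.
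\end{proof}

Combining the two lemmas settles the case of a prime.

\begin{prop}\label{P:prime}
Let $P$ be a homogeneous prime with $\deg(S/P)=d$. Let $\Sigma$ be a finite set of primes containing $P$ at which $S/P$ is regular. Then $P$ has a $d$-approximation that is tight at every member of $\Sigma$.
\end{prop}

\begin{proof}
If $P=\m$, take $F=S$ and let $E$ be the minimal resolution of $\m$. Assume that $P\neq\m$. For each $\q\in\Sigma$ choose a closed point $z_\q\in V(\q)$ at which $\Spec(R)$ is smooth. For general linear forms $\theta_0,\dots,\theta_s$, the map $\Spec(R)\to\Spec(A)$ is finite and induces an isomorphism on the tangent space at each $z_\q$. It is then \'etale at these points.

Take $T$, $T'$ and $J_a$ from Lemma \ref{L:sheets}, and $M$ and $\lambda$ from Lemma \ref{L:module}. The module $M'=M\otimes_AS$ is a graded $T'$-module. It has regularity at most $0$ over $S$, since an $A$-free resolution of $M$ remains exact after tensoring with $S$. We write $\lambda$ also for the induced surjection $M'\to S$.

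Let $K_a$ be the Koszul complex over $T'$ on the given generators of $J_a$, with its last term removed and shifted so that
\[
(K_a)_i=\textstyle\bigwedge^{i+1}\bigl(T'(-1)^e\bigr)\qquad(i\geq0).
\]
The removed differential is a morphism $K_a\to T'$ with image $J_a$. It is a homotopy equivalence at every prime not containing $J_a$. Tensoring these morphisms over $T'$ gives
\[
\varphi':\ E'=M'\otimes K_1\otimes\dots\otimes K_d\ \longrightarrow\ M' .
\]
Its image is $J_1\cdots J_dM'$, and $E'_i$ is a direct sum of copies of $M'(-d-i)$.

Regard $E'$ as a complex of $S$-modules. Let $E\to E'$ and $F\to M'$ be minimal free resolutions, and lift $\varphi'$ to $\varphi:E\to F$. The complex $F$ is $0$-regular. The vector space $E_i\otimes\KK=\Tor_i^S(E',\KK)$ is filtered by subquotients of the spaces $\Tor^S_{i-l}(E'_l,\KK)$. These live in degrees at most $(d+l)+(i-l)=d+i$, so $E$ is $d$-regular.

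By Lemma \ref{L:sheets}(1), a prime of $T'$ that does not contain $P$ contains no $J_a$. This proves (a). If $w\in J_1\cdots J_dM'$, then $hw\in PM'$ by Lemma \ref{L:sheets}(2), and so $h\lambda(w)\in P$. Since $P$ is prime and $P\cap A=0$, we get $\lambda(w)\in P$. This proves (b).

Finally, let $W=\coker H_0(\varphi)=M'/J_1\cdots J_dM'$. By Lemma \ref{L:sheets}(3), the support of $PW$ does not contain $z_\q$. As this support is closed, it does not contain $\q$.
\end{proof}

\begin{lem}\label{L:product}
The tensor product of a $d$-approximation of $I$ and a $d'$-approximation of $I'$ is a $(d+d')$-approximation of $II'$. If the first is tight at $\q$ and $I'\not\subset\q$, then the product is tight at $\q$.
\end{lem}

\begin{proof}
Regularity bounds of free complexes add under tensor product. A tensor product of quasi-isomorphisms between free complexes is a quasi-isomorphism, which gives (a). Since $H_0$ commutes with tensor products of free complexes, $\lambda\otimes\lambda'$ satisfies (b). If $I'\not\subset\q$, then $H_0(\varphi')$ is an isomorphism at $\q$. The cokernel of $H_0(\varphi\otimes\varphi')$ there is $\coker H_0(\varphi)\otimes H_0(F')$, which is annihilated by $I$.
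\end{proof}

We can now prove the Main Theorem, with an addition that will be needed in the next section.

\begin{ther}\label{T:precise}
Let $I$ be a proper ideal of arithmetic degree $d$, and let $\Sigma$ be a finite set of primes containing $I$ at which $S/I$ is regular. There is a free complex $G$ satisfying \textup{(i)}, \textup{(ii)} and \textup{(iii)} of the Main Theorem such that $I$ annihilates $H_0(G)_\q$ for every $\q\in\Sigma$.
\end{ther}

\begin{proof}
Let $I_0=\prod_PP^{\mu_P}$, where $P$ runs over the associated primes of $S/I$. We recall why $I_0\subset I$. Let $D_i$ be the largest submodule of $S/I$ of dimension at most $i$. The module $D_i/D_{i-1}$ embeds in the sum of its localizations at the associated primes $P$ with $\dim(S/P)=i$, and these localizations have length $\mu_P$. It is therefore annihilated by the product of the corresponding $P^{\mu_P}$. Multiplying over all $i$ gives the inclusion.

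Each $\q\in\Sigma$ contains exactly one associated prime $P$, and for this prime $\mu_P=1$ and $I_\q=P_\q=(I_0)_\q$. Proposition \ref{P:prime} and Lemma \ref{L:product} thus give a $d$-approximation of $I_0$ that is tight on $\Sigma$. Since $I_0\subset I$ and the two ideals have the same radical, it is also a $d$-approximation of $I$, tight on $\Sigma$.

Let $G$ be the cone of $\varphi$. Then $G_i=F_i\oplus E_{i-1}$, which gives (i). Condition (a) gives (ii). Since $H_0(G)=\coker H_0(\varphi)$, condition (b) gives (iii), and tightness gives the last assertion.
\end{proof}

\section{Regularity of Intersections}

Throughout this section $I_1,\dots,I_k$ are proper ideals of arithmetic degrees $d_1,\dots,d_k$, defining subschemes $X_1,\dots,X_k$ of $\PP^n$. We put
\[
I=I_1+\dots+I_k,\qquad r=\sum_{i=1}^k(d_i-1).
\]
Let $\Sigma$ be a finite set of primes containing $I$ at which every $S/I_i$ is regular. Tensor together the complexes that Theorem \ref{T:precise} provides for the $I_i$. The result is an $r$-regular free complex $G$ with homology supported on $V(I)$, such that
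\begin{equation}\label{E:G}
H_0(G)\twoheadrightarrow S/I\qquad\text{and}\qquad I\cdot H_0(G)_\q=0\ \text{ for all }\q\in\Sigma .
\end{equation}
Note that the induced surjection $H_0(G)/IH_0(G)\to S/I$ splits, because it is a map of graded $S/I$-modules.

The only nonzero local cohomology of $G_i$ is $H^{n+1}_\m(G_i)$, and it lives in degrees at most $r+i-n-1$. Hence
\begin{equation}\label{E:hyper}
\HH^l_\m(G)_t=0\qquad\text{for }t>r-l .
\end{equation}

Our general inequality is stated for a complex $F$, so that it applies both to free resolutions and to Koszul complexes.

\begin{ther}\label{T:tensor}
Let $F$ be a free complex whose homology is supported on the support of $N=H_0(F)\neq0$. Put $c=\dim(S/I)$ and $\delta=\dim(N/IN)$. Then
\begin{equation}\label{E:bound}
a_j(N/IN)+j\ \leq\ r+\max_{0\leq i\leq c-j}\bigl(t_i(F)-i\bigr)
\end{equation}
for $j=\delta$. The same holds for $j=\delta-1$, provided that every $S/I_i$ is regular at each $\delta$-dimensional prime in the support of $N/IN$.
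\end{ther}

\begin{proof}
For $j=\delta$ take $\Sigma$ to be empty. For $j=\delta-1$ take it to be the set of primes in the statement. Let $C=G\otimes F$ and $W=H_0(C)=H_0(G)\otimes N$.

The homology of $G$ has dimension at most $c$, so $\HH^l_\m(G)=0$ for $l>c$. Filtering $C$ by the terms of $F$, we see that $\HH^j_\m(C)$ is filtered by subquotients of the modules
\[
\HH^{j+i}_\m(G)\otimes F_i,\qquad 0\leq i\leq c-j .
\]
By (\ref{E:hyper}) these live in degrees at most $r-j-i+t_i(F)$. It therefore suffices to show that $H^j_\m(N/IN)$ is a quotient of $\HH^j_\m(C)$. We check that each of the maps
\[
\HH^j_\m(C)\to H^j_\m(W)\to H^j_\m(W/IW)\to H^j_\m(N/IN)
\]
is surjective.

The obstructions for the first map lie in the modules $H^{j+1+i}_\m(H_i(C))$ with $i\geq1$. All the homology of $C$ is supported on the support of $N/IN$, and $j+2>\delta$, so these modules vanish. The obstruction for the second map lies in $H^{j+1}_\m(IW)$. We always have $\dim(IW)\leq\delta$, and when $j=\delta-1$ we have $\dim(IW)<\delta$ by (\ref{E:G}). So this module vanishes too. The third map is split, as noted after (\ref{E:G}).
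\end{proof}

Taking $k=1$ and a minimal resolution for $F$, we obtain Caviglia's inequality (\ref{E:Caviglia}) with $d-1$ in place of $\reg(S/I)$.

\begin{cor}\label{C:Caviglia}
Let $I$ be a proper ideal of arithmetic degree $d$, and let $N$ be a module. Suppose that $N/IN$ has finite length, or that it has dimension one and $S/I$ is regular at its minimal primes. Then
\[
\reg(N/IN)\leq\reg(N)+d-1 .
\]
\end{cor}

Taking $F=S$ and $\delta=0$, we obtain the additive Nullstellensatz.

\begin{cor}\label{C:null}
If $X_1\cap\dots\cap X_k=\emptyset$, then $I_1+\dots+I_k\supset\m^{r+1}$.
\end{cor}

Any $d$ distinct points impose independent conditions on forms of degree $d-1$. The same now follows for disjoint varieties of any dimension.

\begin{cor}\label{C:disjoint}
Let $Y_1,\dots,Y_l$ be pairwise disjoint reduced subschemes of $\PP^n$ whose degrees add up to $d$. Then $S_t\to\bigoplus_i(S/I_{Y_i})_t$ is surjective for all $t\geq d-1$.
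\end{cor}

\begin{proof}
We may assume that $l\geq2$. Let $Y_i'$ be the union of the $Y_j$ with $j\neq i$. By Corollary \ref{C:null}, $I_{Y_i}+I_{Y_i'}\supset\m^{d-1}$. So every form of degree $t$ agrees on $Y_i$ with a form that vanishes on $Y_i'$.
\end{proof}

Next comes Macaulay's theorem on an arbitrary variety.

\begin{cor}\label{C:Macaulay}
Let $X\subset\PP^n$ be a reduced subscheme of dimension $s$ and degree $d$. Let $f_0,\dots,f_l$ be forms of degrees $b_0\geq\dots\geq b_l\geq1$ with no common zero on $X$. Then $I_X+(f_0,\dots,f_l)$ contains every form of degree at least
\[
(b_0-1)+\dots+(b_s-1)+d .
\]
\end{cor}

\begin{proof}
Necessarily $l\geq s$. Apply Theorem \ref{T:tensor} to the Koszul complex $F$ on $f_0,\dots,f_l$. Here $\delta=0$ and $c=s+1$, and $t_i(F)-i=\sum_{h<i}(b_h-1)$ for $0\leq i\leq s+1$.
\end{proof}

We turn to nonempty intersections. In the following theorem the remaining connected components of the intersection may have any dimension.

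\begin{ther}\label{T:curves}
Let $Z$ be a union of connected components of the scheme $X_1\cap\dots\cap X_k$. Suppose that $Z$ is finite, or that $\dim(Z)=1$ and every $X_i$ is smooth at the generic points of the one-dimensional components of $Z$. Then
\[
\reg(Z)\leq\sum_{i=1}^k(d_i-1)+1 .
\]
\end{ther}

\begin{proof}
We may assume that $n\geq1$. Let $\Sigma$ consist of the primes of the one-dimensional components of $Z$, and let $\mathcal G$ be the complex of sheaves associated with $G$. Since $G$ is $r$-regular, the cohomology of line bundles on $\PP^n$ gives
\begin{equation}\label{E:sheaf}
(G_0)_r\twoheadrightarrow\HH^0(\mathcal G(r))\qquad\text{and}\qquad\HH^1(\mathcal G(r-1))=0 .
\end{equation}
Because $Z$ is open and closed in the intersection, $\mathcal G$ splits in the derived category as $\mathcal G'\oplus\mathcal G''$, where the homology of $\mathcal G'$ is supported on $Z$ and that of $\mathcal G''$ is supported away from $Z$. Let $\mathcal H$ be the zeroth homology sheaf of $\mathcal G'$. For $i\geq0$ and all $t$, consider the maps
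\[
\HH^i(\mathcal G'(t))\to H^i(\mathcal H(t))\to H^i((\mathcal H/I\mathcal H)(t))\to H^i(\OO_Z(t)).
\]
The first is surjective because $\dim(Z)\leq1$. The second is surjective because $I\mathcal H$ has finite support, by (\ref{E:G}). The third is split.

By (\ref{E:sheaf}) it follows that $H^1(\OO_Z(r-1))=0$ and that $(G_0)_r\to H^0(\OO_Z(r))$ is surjective. The latter map factors through $(S/I)_r$, so $S_r\to H^0(\OO_Z(r))$ is surjective. These two facts say that the ideal sheaf of $Z$ is $(r+1)$-regular.
\end{proof}

The last result concerns all the local cohomology of a single ideal. It says that a class violating the bound $\reg\leq\deg$ never extends to all infinitesimal neighborhoods.

\begin{ther}\label{T:formal}
Let $I$ be a proper ideal of arithmetic degree $d$. For all large $v$ and all $j$, the natural map
\[
H^j_\m(S/I^v)\to H^j_\m(S/I)
\]
is zero in degrees $\geq d-j$. In particular, if these maps are all surjective, then $\reg(I)\leq d$.
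\end{ther}

\begin{proof}
Choose $g\in G_0$ of degree zero mapping to $1\in S/I$. The homology of $G$ is annihilated by a power of $I$. So in the derived category of graded modules
\[
\varinjlim_v\Hom(S/I^v,G)=\HH^0_I(G)_0=H_0(G)_0 ,
\]
and $g:S\to G$ factors through $S/I^v$ for large $v$. The composite $S/I^v\to G\to S/I$ sends $1$ to $1$, so it is the natural map. Now apply (\ref{E:hyper}) with $r=d-1$.
\end{proof}

The surjectivity hypothesis holds when $(S/I)_\m$ is cohomologically full in the sense of \cite{DDM}.

\section{Sharpness and Counterexamples}

We first show that the bounds cannot be lowered.

\begin{exam}
Let $X_i$ be defined by $e_i-1$ general linear forms and one general form of degree $d_i$, where $\sum e_i\leq n+1$. Then $S/I$ is a complete intersection of regularity exactly $r=\sum(d_i-1)$. For $\sum e_i=n+1$ this shows that Corollary \ref{C:null} is sharp. For $\sum e_i=n$ or $n-1$ it shows that Theorem \ref{T:curves} is sharp. In the same way, equality holds in Corollaries \ref{C:Caviglia} and \ref{C:Macaulay} when a hypersurface is cut by a system of parameters. Hypersurfaces also show that $d-1$ cannot be lowered in the Main Theorem, since a smaller number would improve Corollary \ref{C:Macaulay}.
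\end{exam}

The next example shows that the smoothness hypothesis in Theorem \ref{T:tensor} and Corollary \ref{C:Caviglia} is needed, even for reduced surfaces. As in \cite{HK}, the cause is an equation of large degree that is quadratic in some of the variables.

\begin{exam}
Let $S=\KK[x_0,x_1,y_0,y_1,y_2]$ and $m\geq2$. Choose five general triples $v_1,\dots,v_5$ of forms of degree $m$ in $x_0,x_1$. For every $x\in\PP^1$, the vectors $v_a(x)$ define five distinct points of $\PP^2$ with no four collinear, since the failure of these conditions has codimension two. These points impose independent conditions on conics.

Let $X\subset\PP^4$ be the union of the five surfaces swept out by the lines joining $(x:0)$ to $(0:v_a(x))$. Each is a linear image of the rational normal scroll $S(1,m)$, so $\deg(X)\leq5m+5$. The ideal $I_X$ is bigraded. Its part of degree two in $y$ is the module of sections of the kernel of a surjection
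\[
\OO_{\PP^1}^6\to\OO_{\PP^1}(2m)^5 .
\]
It is therefore generated by one form $f$, of degree $10m$ in $x$, and $f\equiv x_0^{10m}f_0(y)\pmod{x_1}$ for a nonzero quadric $f_0$.

Let $N=S/((x_1)+(y_0,y_1,y_2)^3)$. Then $\reg(N)=2$, and $N/I_XN$ has dimension one. The class of $x_0^{10m-1}f_0$ is a nonzero socle element of $N/I_XN$. Hence
\[
\reg(N/I_XN)\geq10m+1>5m+6\geq\reg(N)+\deg(X)-1 .
\]
\end{exam}

Finally, Theorem \ref{T:tensor} extends neither to $j=\delta-2$ nor to higher Tor modules.

\begin{exam}
In characteristic zero, Han and Kwak \cite{HK} construct an integral surface $X\subset\PP^4$ of degree $33$ with $\reg(X)\geq34$. Take $N=S$, so that $\delta=3$ and the smoothness hypothesis holds. Inequality (\ref{E:bound}) holds for $j=2,3$, and $H^0_\m(S/I_X)=0$. It must therefore fail for $j=1$.

Now let $A$ be a linear Noether normalization of $S/I_X$, and take $N=S/A_+S$. Then $\Tor_i^S(S/I_X,N)=\Tor_i^A(S/I_X,\KK)$. These modules compute $\reg(S/I_X)$, so one of them is nonzero in a degree greater than $\deg(X)-1+i$. By Corollary \ref{C:Caviglia} this does not happen for $i=0$.
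\end{exam}

It remains open whether $d$ can be replaced by $\deg(X)-\codim(X)+1$ in the Main Theorem when $X$ is reduced, nondegenerate and connected in codimension one. For curves it can, by \cite{Gia}, with $G$ the minimal free resolution.

\end{document}
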